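\documentclass[12pt]{amsart}
\usepackage[margin=0.9in]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[colorlinks,linkcolor=black,citecolor=black]{hyperref}
\numberwithin{equation}{section}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\uInd}{\text{\rm u-Ind}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cU}{\mathcal U}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{\textbf{Remark}}

\title[Plancherel support and smooth distinction]{Plancherel Support and Smooth Distinction for Arbitrary Reductive Subgroups of $p$-adic Groups}
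\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a connected reductive group over a non-Archimedean local field of characteristic zero, and let $H$ be any connected reductive subgroup. We prove that every irreducible tempered $H$-distinguished representation of $G$ lies in the Plancherel support of $L^2(H\backslash G)$. If $H$ contains the split center of $G$, we prove that a square-integrable representation has the same multiplicity in $C^\infty(H\backslash G)$ as in $L^2(H\backslash G)$. Both results hold with the trivial representation of $H$ replaced by an arbitrary unitary one, and so give a Frobenius reciprocity law between smooth restriction and unitary induction.

The space $H\backslash G$ is not assumed to be symmetric, wavefront, spherical or tempered, and integrals of matrix coefficients over $H$ are allowed to diverge exponentially. The case of $\Sp_{2n}\backslash\GL_{2n+1}$ is a conjecture of Mukherjee. The proof combines a Patterson--Sullivan limit with a steepest descent on the Bruhat--Tits building.
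\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a non-Archimedean local field of characteristic zero, let $G$ be a connected reductive group over $F$, and let $H\subset G$ be a connected reductive subgroup. We use the same letters for the groups of $F$-points and put $X=H\backslash G$. Two sets of irreducible representations of $G$ are attached to $X$. The smooth spectrum consists of the $H$-distinguished representations, those with
\[
\Hom_H(\pi,\one)\neq0.
\]
The Plancherel support consists of the unitary representations weakly contained in $L^2(X)$. Local periods belong to the first set, while the local conjectures of \cite{SV} describe the second. Almost every representation in the Plancherel decomposition is distinguished \cite{Bernstein}. The converse fails: if $H$ is the split torus of $G=\PGL_2$, then the complementary series are distinguished, but $L^2(X)$ is tempered. We show that such a failure never occurs for a tempered representation.

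Our starting point is the paper \cite{Muk}, which compares the two spectra for
\[
\Sp_{2n}\backslash\GL_{2n+1}\qquad\text{and}\qquad P(\Sp_{2n})\backslash\GL_{2n},
\]
where $P(\Sp_{2n})$ is the stabilizer of a nonzero vector. Both Plancherel decompositions are determined there. For the second space, whose stabilizer is not reductive, there are distinguished square-integrable representations outside the Plancherel support \cite[Theorem~1.5]{Muk}. For the first space, \cite[Conjecture~1.7]{Muk} predicts that no tempered representation behaves in this way, and this is proved for $n\leq2$. Our results show that the prediction holds for every reductive stabilizer.

Earlier results of this kind use the geometry of $X$ at infinity. For symmetric spaces, Kato and Takano proved that a distinguished square-integrable representation embeds in $L^2(X)$ \cite[Proposition~4.10]{KT}; see \cite{Takeda} for the tempered analogue of their criterion. For wavefront spherical varieties of split groups, the asymptotics of \cite[\S5]{SV} express the exponents of an invariant functional through Jacquet modules, where Casselman's criterion applies. When matrix coefficients are integrable over $H$, these methods also produce the functionals as integrals \cite[Theorem~6.4.1]{SV}, \cite{Zhang}. The space $\Sp_{2n}\backslash\GL_{2n+1}$ is not wavefront, and for a non-spherical subgroup the wavefront argument is not available at all. Integration over $H$ is no substitute in general. For instance, if $H=\SL_n\subset\GL_{n+1}$ and $n\geq3$, the integral of the Harish-Chandra function over $H$ diverges exponentially.

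\subsection{Main results}

Let $\sigma$ be a unitary representation of $H$ on a separable Hilbert space; it need not be irreducible or tempered. For a smooth representation $(\pi,V)$ of $G$, we write $\Hom_H(\pi,\sigma)$ for the space of all $H$-equivariant linear maps from $V$ to this Hilbert space, with no continuity condition. We write $\uInd_H^G\sigma$ for unitary induction, so that $\uInd_H^G\one=L^2(X)$.

\begin{thm}\label{thm:tempered}
Let $\pi$ be an irreducible tempered representation of $G$. If $\Hom_H(\pi,\sigma)\neq0$, then $\pi$ is weakly contained in $\uInd_H^G\sigma$. In particular, every irreducible tempered $H$-distinguished representation lies in the Plancherel support of $L^2(H\backslash G)$.
\end{thm}

For square-integrable representations we obtain an equality of multiplicities. Let $A_G$ be the maximal split torus in the center of $G$.

\begin{thm}\label{thm:discrete}
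Suppose that $A_G\subset H$, and let $\pi$ be an irreducible unitary representation of $G$ that is square-integrable modulo the center. Then evaluation at the identity,
\[
\Hom_G\bigl(\pi,\uInd_H^G\sigma\bigr)\longrightarrow\Hom_H(\pi,\sigma),
\]
is injective, and its image is dense for pointwise convergence. The two spaces are either both infinite-dimensional or both finite-dimensional, and in the second case the map is an isomorphism.
\end{thm}

Both theorems follow from a bound on generalized matrix coefficients. Let $\cB$ be the extended building of $G$, with a base point $o$, and let $Y\subset\cB$ be the building of $H$. The function $t(Hg)=d(go,Y)$ measures size on $X$. For $\ell\in\Hom_H(\pi,\sigma)$, define the critical exponent
\begin{equation}\label{eq:critical}
s(\ell)=\inf\Bigl\{s\in\mathbb R:\ \int_X\|\ell(\pi(g)v)\|^2e^{-2s\,t(g)}\,dg<\infty\ \text{ for all }v\in V\Bigr\}.
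\end{equation}
No bound can hold for every $\ell$, as the case $H=1$ shows. In Section~\ref{sec:level} we define the maps of \emph{finite level}. They are dense in $\Hom_H(\pi,\sigma)$, and they exhaust this space whenever it is finite-dimensional. Let $\Xi$ be the Harish-Chandra function of $G$.

\begin{thm}\label{thm:growth}
There is a constant $c_0>0$, depending only on $G$ and $H$, with the following property. Let $\pi$ be an irreducible unitary representation of $G$, and let $\ell\in\Hom_H(\pi,\sigma)$ have finite level.
\begin{enumerate}[label=\textup{(\arabic*)},leftmargin=2em]
\item If $\nu\geq0$ and every smooth matrix coefficient of $\pi$ is $O\bigl(\Xi(g)e^{\nu d(o,go)}\bigr)$, then $s(\ell)\leq\nu/c_0$. In particular, $s(\ell)\leq0$ if $\pi$ is tempered.
\item If $A_G\subset H$ and $\pi$ is square-integrable modulo the center, then $s(\ell)<0$.
\end{enumerate}
\end{thm}

The next corollary explains in general terms why the square-integrable representations of $\GL_{2n+1}$ have no symplectic period \cite[Theorem~1.4]{Muk}: the subgroup is centralized by a split torus.

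\begin{cor}\label{cor:centralizer}
Let $\pi$ be irreducible and tempered, and suppose that $\Hom_H(\pi,\sigma)$ is finite-dimensional.
\begin{enumerate}[label=\textup{(\arabic*)},leftmargin=2em]
\item Every element of the centralizer of $H$ in $G$ acts on $\Hom_H(\pi,\sigma)$ with eigenvalues of absolute value one.
\item Suppose that $A_G\subset H$ and that $H$ is centralized by a split torus not contained in $H$. If $\pi$ is square-integrable modulo the center, then $\Hom_H(\pi,\sigma)=0$.
\end{enumerate}
\end{cor}

Theorem~\ref{thm:tempered} turns any explicit Plancherel formula into a necessary condition for smooth distinction. The formula of \cite{Muk} gives the conjecture stated there.

\begin{cor}\label{cor:symplectic}
An irreducible tempered representation of $\GL_{2n+1}(F)$ is $\Sp_{2n}(F)$-distinguished if and only if it is of the form $\pi_n\times\pi_{n+1}$, with $\pi_n$ and $\pi_{n+1}$ irreducible tempered representations of $\GL_n(F)$ and $\GL_{n+1}(F)$.
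\end{cor}

The proof of Theorem~\ref{thm:growth} has three parts. First, we project $V$ orthogonally onto the span of the vectors fixed by the Moy--Prasad groups $G_{x,r+}$ with $x\in Y$. This is a version of the support projections of Meyer and Solleveld \cite{MS}, which grew out of \cite{SS}, for a set that is convex only in the metric sense; see also \cite{BS}. A map factoring through this projection detects only those characters of $G_{x,r}/G_{x,r+}$ that become trivial when $x$ moves towards $Y$.

Second, we apply the construction of Patterson and Sullivan \cite{Patterson,Sullivan} to the measures $\|\ell(\pi(g)v)\|^2dg$. The result is a Hermitian form on $V$ that transforms by a character of a parabolic subgroup $P$, with exponent $s(\ell)$. The subgroup $H$ plays no further role. In the wavefront case such a form comes from the Jacquet module along $P$. In general it does not, so Casselman's criterion cannot be used.

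Third, we bound the exponent directly. We move a vector through the building along the direction of steepest descent allowed by its character, in the spirit of Kempf's optimal one-parameter subgroups \cite{Kempf}. The vector splits at each wall. Invariance under $P$ makes many of the pieces orthogonal, and the loss caused by the others is exactly cancelled by the decay of $\Xi$.

\subsection{Organization of the paper}

Section~\ref{sec:prelim} collects the facts about buildings that we use. Section~\ref{sec:level} studies maps of finite level. Section~\ref{sec:limit} constructs the limit form, and Section~\ref{sec:descent} bounds its exponent. The results stated above are deduced in Section~\ref{sec:proofs}.

\section{Notation and preliminaries}\label{sec:prelim}

\subsection{Notation and conventions}

Throughout, $(\pi,V)$ is an irreducible smooth unitary representation of $G$, and we write $gv$ for $\pi(g)v$. The space $V$ is admissible and has countable dimension. By a \emph{form} on $V$ we mean a positive semidefinite Hermitian form $Q$, and we put $Q(v)=Q(v,v)$. By the Cauchy--Schwarz inequality, the vectors with $Q(v)=0$ form a subspace. We fix an invariant measure on $X$. For a parabolic subgroup $P$, let $\delta_P(p)$ be the absolute value of the determinant of $p$ on the Lie algebra of the unipotent radical. The letter $C$ denotes a positive constant that may change from line to line.

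\subsection{The building}

We refer to \cite{BT,KP} for Bruhat--Tits theory and to \cite{BH} for CAT(0) geometry. The extended building $\cB$ is a proper CAT(0) space, on which $G$ acts properly and cocompactly by isometries. The stabilizer $G_x$ of a point is compact and open. Let $\overline\cB=\cB\cup\partial\cB$ be the visual compactification. The functions
\[
b_x(y)=d(y,x)-d(o,x),\qquad x,y\in\cB,
\]
extend continuously to $x\in\overline\cB$. For $\zeta\in\partial\cB$ we obtain the convex Busemann function $b_\zeta$. The stabilizer $P_\zeta$ is a parabolic subgroup, possibly $G$ itself, and
\[
b_\zeta(py)=b_\zeta(y)+b_\zeta(po),\qquad p\in P_\zeta.
\]
The quotient $G\backslash\partial\cB$ is a compact metrizable space, and $G\zeta\simeq G/P_\zeta$.

Call an apartment \emph{adapted to $\zeta$} if $\zeta$ lies in its boundary. In such an apartment $\zeta$ is a unit vector, $b_\zeta(x+u)=b_\zeta(x)-\langle\zeta,u\rangle$, and the roots of $P_\zeta$ are those with $\alpha(\zeta)\geq0$. Every chamber lies in an adapted apartment. The group $P_\zeta$ permutes the adapted apartments transitively, and $P_\zeta\cap G_y$ permutes transitively those containing $y$.

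\begin{lem}\label{lem:affine}
If $b_\zeta$ is affine on a segment $[y,z]$, then $[y,z]$ lies in an apartment adapted to $\zeta$.
\end{lem}

\begin{proof}
The derivative of $b_\zeta$ in a given direction is minus the cosine of the angle between that direction and $\zeta$. Hence the angles at $y$ and $z$ of the ideal triangle $(y,z,\zeta)$ add up to two right angles. By \cite[Proposition~II.9.3]{BH}, its convex hull is isometric to a convex subset of the Euclidean plane. Its projection to the reduced building is again flat and convex, so it lies in an apartment \cite[Theorem~11.53]{AB}.
\end{proof}

\subsection{Moy--Prasad groups}

Let $\cA$ be the apartment of a maximal split torus $S$. Let $Z$ be the centralizer of $S$, let $\Phi$ be the set of indivisible roots, and let $U_\alpha$ be the root groups. For $x\in\cA$ and $r>0$, put $U_{\alpha,x,r}=U_\alpha\cap G_{x,r}$, and similarly for $r+$. We use the following standard properties of the Moy--Prasad groups \cite{MP}, \cite[Chapter~13]{KP}.
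\begin{enumerate}[label=\textup{(M\arabic*)},leftmargin=3em]
\item The group $G_{x,r}$ is the product, bijectively and in any order, of the groups $U_{\alpha,x,r}$ and a subgroup $Z_r\subset Z$ that is independent of $x$. The same holds for $r+$. Intersections of such groups with one another, or with a parabolic subgroup containing $Z$, are computed factor by factor.
\item The groups $U_{\alpha,x,r}$ and $U_{\alpha,x,r+}$ depend only on $\alpha(x)$ and increase with it. If $r'\geq r$ and $\alpha(y-x)>r'-r$, then $U_{\alpha,x,r}\subset U_{\alpha,y,r'+}$. There is a constant $C_1$, depending only on $G$, such that $G_{x,r'+}\subset G_{y,r+}$ whenever $r'\geq r+C_1d(x,y)$.
\item The quotient $G_{x,r}/G_{x,r+}$ is a finite abelian group.
\end{enumerate}
Let $\lambda_\alpha$ be the positive multiple of $\alpha$ such that an element of $S$ translating $\cA$ by $u$ multiplies the Haar measure of $U_\alpha$ by $e^{\lambda_\alpha(u)}$. Then $\lambda_{-\alpha}=-\lambda_\alpha$. Since $S$ acts cocompactly on $\cA$, for fixed $x$ and $r$ we have
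\begin{equation}\label{eq:volume}
\vol(U_{\alpha,x+u,r})\asymp\vol(U_{\alpha,x+u,r+})\asymp e^{\lambda_\alpha(u)}.
\end{equation}

Fix $r>0$ and abbreviate $J_x=G_{x,r}$ and $K_x=G_{x,r+}$. Let $V_x=V^{K_x}$, and let $e_x$ be the orthogonal projection onto $V_x$. The facets of $\cB$ have a $G$-invariant locally finite subdivision into relatively open convex polyhedra, which we call \emph{cells}, on each of which $J_x$ and $K_x$ are constant. If $x$ lies in the closure of the cell of $z$, then
\begin{equation}\label{eq:nested}
K_x\subset K_z\subset J_z\subset J_x.
\end{equation}
For each $x$, choose a closed ball $B_x$ with center $x$ and radius $\epsilon_x\leq1$ that meets only cells whose closure contains $x$. We may assume that $\epsilon_{gx}=\epsilon_x$. For $x+u\in B_x\cap\cA$, properties (M1), (M2) and \eqref{eq:nested} give
\begin{equation}\label{eq:local}
K_{x+u}=K_x\prod_{\alpha(u)>0}U_{\alpha,x,r},\qquad
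J_{x+u}=K_xZ_r\prod_{\alpha(u)\geq0}U_{\alpha,x,r}.
\end{equation}

A \emph{marked point} is a pair $(x,\xi)$, where $\xi$ is a character of $J_x/K_x$. Let $V_{x,\xi}\subset V_x$ be the $\xi$-eigenspace, so that $V_x=\bigoplus_\xi V_{x,\xi}$, and put
\[
D(x,\xi)=\{z\in B_x:\ \xi\text{ is trivial on }K_z\}.
\]
This is a compact union of segments issuing from $x$. For $z\in B_x$, the operator $e_z$ is the identity on $V_{x,\xi}$ if $z\in D(x,\xi)$, and is zero on $V_{x,\xi}$ otherwise.

\begin{lem}\label{lem:geodesic}
If $z\in[x,x']$, then $K_z=(K_z\cap K_x)(K_z\cap K_{x'})$ and $e_{x'}e_ze_x=e_{x'}e_x$. In particular, each $D(x,\xi)$ is convex.
\end{lem}

\begin{proof}
Take an apartment containing $x$ and $x'$. By (M2), $U_{\alpha,z,r+}$ lies in $K_x$ if $\alpha(x-x')\geq0$, and in $K_{x'}$ otherwise. Now (M1) gives the first assertion, and the others follow from it.
\end{proof}

For $\zeta\in\partial\cB$, define the \emph{speed} of a marked point by
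\begin{equation}\label{eq:speed}
c_\zeta(x,\xi)=\max\Bigl\{\frac{b_\zeta(x)-b_\zeta(z)}{d(x,z)}:\ z\in D(x,\xi),\ z\neq x\Bigr\},
\end{equation}
with the value $-\infty$ if $D(x,\xi)=\{x\}$. Since $b_\zeta$ is affine on the closure of each cell, it suffices to take $d(x,z)=\epsilon_x$. Thus the maximum exists, and the sets $\{\zeta:c_\zeta(x,\xi)\geq c\}$ are closed.

\begin{lem}\label{lem:finite}
For fixed $\zeta$, the speed takes only finitely many values.
\end{lem}

\begin{proof}
The ball $B_x$ is covered by the adapted apartments through $x$. By \eqref{eq:local}, the intersection of $D(x,\xi)$ with one of them is defined in $B_x$ by the inequalities $\alpha(u)\leq0$, for $\alpha$ in some subset $\Psi\subset\Phi$. The adapted apartments are conjugate under $P_\zeta$. Hence every finite speed is the maximum of $\langle\zeta,u\rangle$ over the unit vectors of one of finitely many cones.
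\end{proof}

\subsection{Matrix coefficients}

If $a\in S$ translates $\cA$ by $u$, then by \cite[Lemme~II.1.1]{Wal},
\begin{equation}\label{eq:Xi}
\Xi(a)^2\leq C(1+|u|)^{N}\exp\Bigl(-\sum_{\alpha(u)>0}\lambda_\alpha(u)\Bigr)
\end{equation}
for some $N$. The smooth matrix coefficients of a tempered representation are $O(\Xi)$ \cite{CHH}. Those of a square-integrable representation are $O\bigl(\Xi(g)(1+\bar d(o,go))^{-M}\bigr)$ for every $M$, where $\bar d$ is the distance in the reduced building \cite[\S III.1]{Wal}.

\subsection{The building of the subgroup}

By Landvogt's theorem \cite[Theorem~2.2.1]{Landvogt}, the extended building of $H$ has an $H$-equivariant embedding in $\cB$ that maps each of its apartments affinely into an apartment of $\cB$. Fix one, and let $Y$ be its image. Then $Y$ is closed and convex, and $H$ acts on it cocompactly. Any two points of $Y$ lie in an $H$-translate of one fixed apartment of $Y$. This is the only place where we use that $H$ is reductive, apart from its unimodularity.

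The function $t(g)=d(go,Y)$ is proper on $X$, and $|t(gg_0)-t(g)|\leq d(o,g_0o)$. The set $\{t\leq R\}$ is contained in the image of $\{g:d(o,go)\leq R+C\}$, so its volume is at most $Ce^{CR}$.

\section{Maps of finite level}\label{sec:level}

For a subset $\Omega\subset\cB$, put $V_\Omega=\sum_{x\in\Omega}V_x$. If $\Omega$ lies in a ball of radius $\rho$, then $\dim V_\Omega\leq Ce^{C\rho}$. We first show that orthogonal projection onto $V_Y$ preserves smooth vectors, with a linear bound on how far it spreads them.

\begin{prp}\label{prp:projection}
There is a constant $C_2$, depending only on $G$ and $H$, with the following property. Let $p\in Y$ and $r'\geq r$, let $v\in V$ be fixed by $G_{p,r'+}$, and put
\[
\rho=C_2(r'-r+1),\qquad \Omega=\{x\in Y:d(x,p)\leq\rho\}.
\]
If $v'$ is the orthogonal projection of $v$ onto $V_\Omega$, then $v-v'$ is orthogonal to $V_Y$. Moreover, $V_\Omega$ is an orthogonal direct sum of subspaces $N_x\subset V_x$ with $x\in\Omega$.
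\end{prp}

\begin{proof}
For $x\in Y$, let $N_x$ be the orthogonal complement in $V_x$ of the sum of the subspaces $V_z\subset V_x$, where $z\in Y\cap B_x$ and $d(z,p)<d(x,p)$.

Let $x'\in Y\setminus\{x\}$ satisfy $d(x',p)\leq d(x,p)$. By the CAT(0) inequality, every interior point $z$ of $[x,x']$ satisfies $d(z,p)<d(x,p)$. Taking $z\in B_x$, we obtain $e_{x'}w=e_{x'}e_zw=0$ for $w\in N_x$, by Lemma~\ref{lem:geodesic}. Hence the spaces $N_x$ are mutually orthogonal.

We claim that, for all $x\in Y$,
\begin{equation}\label{eq:span}
V_x\subset\bigoplus_{d(x',p)\leq d(x,p)}N_{x'}.
\end{equation}
Otherwise, choose counterexamples $x_n$ converging to a point $x$, with $d(x_n,p)$ tending to the infimum of the distances from $p$ to the counterexamples. For large $n$ we have $V_{x_n}\subset V_x$ and $d(x_n,p)\geq d(x,p)$, so $x$ is a counterexample too. But $V_x$ is the sum of $N_x$ and of spaces $V_z$ with $z$ closer to $p$, and these satisfy \eqref{eq:span}. This contradiction proves the claim. Thus
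\[
V_Y=\bigoplus_{x\in Y}N_x,\qquad V_\Omega=\bigoplus_{x\in\Omega}N_x.
\]

It remains to choose $C_2$ so that $v\perp N_x$ whenever $d(x,p)>\rho$. Fix an apartment of $Y$, contained in an apartment $\cA$ of $\cB$. Cover its space of translations by finitely many simplicial cones, such that no root of $G$ takes both signs on one cone, and each cone is generated by unit vectors with pairwise positive inner products. After translating by $H$, we may assume that $x$ and $p$ lie in this apartment. Write
\[
p-x=\sum_i t_i\omega_i,\qquad t_i\geq0,
\]
in terms of the generators of one of the cones, with $t_1$ the largest coefficient. Then $t_1\geq d(x,p)/\dim Y$ and $\langle\omega_1,p-x\rangle>0$. Hence $z=x+\epsilon\omega_1$ lies in $Y\cap B_x$ and is closer to $p$ than $x$, for small $\epsilon>0$.

If $\alpha(\omega_1)>0$, then $\alpha$ is nonnegative on the cone. Since there are only finitely many roots and generators, a suitable $C_2$ gives
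\[
\alpha(p-x)\geq t_1\alpha(\omega_1)\geq d(x,p)/C_2>r'-r.
\]
By (M2), $U_{\alpha,x,r}$ then fixes $v$. So \eqref{eq:local} gives $e_xv=e_zv\in V_z$, and therefore $v\perp N_x$.
\end{proof}

Consequently $V=V_Y\oplus V_Y^\perp$. Let $u_r:V\to V_Y$ be the projection, which is $H$-equivariant. We say that $\ell\in\Hom_H(\pi,\sigma)$ has \emph{level $r$} if $\ell=\ell\circ u_r$, and \emph{finite level} if this holds for some $r>0$. The spaces $V_Y$ increase with $r$, so a map of level $r$ also has every larger level.

\begin{lem}\label{lem:dense}
Let $\ell\in\Hom_H(\pi,\sigma)$. On any finite-dimensional subspace of $V$, the map $\ell$ agrees with a map of finite level. If $\Hom_H(\pi,\sigma)$ is finite-dimensional, then $\ell$ itself has finite level.
\end{lem}

\begin{proof}
The map $\ell\circ u_r$ has level $r$ and agrees with $\ell$ on $V_x$ for $x\in Y$. These spaces exhaust $V$ as $r$ grows. If $\Hom_H(\pi,\sigma)$ is finite-dimensional, its elements are determined by their restrictions to one finite-dimensional subspace.
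\end{proof}

Put
\[
c_0=\bigl(1+C_2(C_1+1)\bigr)^{-1}.
\]
This constant is independent of $r$, $\pi$ and $\sigma$.

\begin{prp}\label{prp:inward}
Let $\ell\in\Hom_H(\pi,\sigma)$ have level $r$.
\begin{enumerate}[label=\textup{(\arabic*)},leftmargin=2em]
\item We have $s(\ell)<+\infty$.
\item If $d(y,Y)\geq1$ and $\ell$ is nonzero on $V_{y,\xi}$, then there is $z\in D(y,\xi)$ with
\[
d(y,z)=\epsilon_y,\qquad d(z,Y)\leq d(y,Y)-c_0\epsilon_y.
\]
\end{enumerate}
\end{prp}

\begin{proof}
Let $v\in V_y$, let $R=d(y,Y)$, and let $p$ be the point of $Y$ nearest to $y$. By (M2), Proposition~\ref{prp:projection} applies with $r'=r+C_1R$. Thus $\ell(v)=\ell(v')$, where $v'$ is the projection of $v$ onto $V_\Omega$ and $\Omega$ has radius $C_2(C_1R+1)$.

The spaces $V_x$ with $x\in Y$ are finite-dimensional and form finitely many $H$-orbits. So $\ell$ is bounded on them uniformly. The vector $v'$ is an orthogonal sum of at most $\dim V_\Omega$ vectors from such spaces, whence $\|\ell(v)\|\leq Ce^{CR}\|v\|$. Since $V$ is spanned by the spaces $V_y$ as soon as $\ell\neq0$, and the volume of $\{t\leq R\}$ grows at most exponentially, this proves (1).

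For (2), take $v\in V_{y,\xi}$ with $\ell(v)\neq0$. Then $e_xv\neq0$ for some $x\in\Omega$, and $d(y,x)\leq R/c_0$ because $R\geq1$. Let $z\in[y,x]$ be at distance $\epsilon_y$ from $y$. Lemma~\ref{lem:geodesic} gives $e_zv\neq0$, so $z\in D(y,\xi)$. The function $d(\cdot,Y)$ is convex and vanishes at $x$. Therefore
\[
d(z,Y)\leq R-\frac{\epsilon_yR}{d(y,x)}\leq R-c_0\epsilon_y.\qedhere
\]
\end{proof}

\section{Limit forms at infinity}\label{sec:limit}

We now convert the growth of $\ell$ on $X$ into a form that is an eigenvector for a parabolic subgroup. Part (1) below is close to the arguments of \cite{Bernstein}.

\begin{prp}\label{prp:limit}
Let $\ell\neq0$ have level $r$, where $r$ is so large that $V_o\neq0$. Suppose that $s=s(\ell)>-\infty$.
\begin{enumerate}[label=\textup{(\arabic*)},leftmargin=2em]
\item If $s=0$, then $\pi$ is weakly contained in $\uInd_H^G\sigma$.
\item There are a point $\zeta\in\partial\cB$ and a nonzero form $Q$ on $V$ such that, with $P=P_\zeta$,
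\begin{gather}
Q(pv)=\delta_P(p)\,e^{2s\,b_\zeta(po)}\,Q(v)\qquad(p\in P,\ v\in V),\label{eq:eigen}\\
Q\text{ vanishes on }V_{x,\xi}\text{ whenever }c_\zeta(x,\xi)<c_0.\label{eq:support}
\end{gather}
If $A_G\subset H$, we may also take $b_\zeta$ to be invariant under $A_G$.
\end{enumerate}
\end{prp}

\begin{proof}
Let $v_1,\dots,v_m$ be a basis of $V_o$, and put $\psi(g)=\sum_i\|\ell(gv_i)\|^2$. The translates of the $v_i$ span $V$. Hence $\int_X\psi\,e^{-2s't}$ converges for $s'>s$ and diverges for $s'<s$. Define
\[
w_n(t)=\exp\Bigl(-2st+\frac1n\min(t,\,2\tau_n-t)\Bigr),\qquad Z_n=\int_X\psi(g)\,w_n(t(g))\,dg.
\]
The integral is finite for each $\tau_n$, and it increases to infinity with $\tau_n$. Choose $\tau_n$ so that $Z_n\geq n$. The functions $w_n$ are uniformly bounded on bounded intervals, and
\begin{equation}\label{eq:slow}
\bigl|\log w_n(t')-\log w_n(t)+2s(t'-t)\bigr|\leq|t'-t|/n.
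\end{equation}

Let $\theta(g)=\pr_{g^{-1}Y}(o)$, where $\pr$ denotes the nearest point projection. This is a locally constant map $X\to\cB$, and $d(o,\theta(g))=t(g)$. For $v,v'\in V$, define a measure on $\overline\cB$ by
\[
\mu_n(v,v')(f)=Z_n^{-1}\int_Xf(\theta(g))\,\langle\ell(gv),\ell(gv')\rangle\,w_n(t(g))\,dg,
\]
and put $\mu_n(v)=\mu_n(v,v)$. The sum $\sum_i\mu_n(v_i)$ is a probability measure. By \eqref{eq:slow}, the mass of $\mu_n(g_0v)$ is at most a constant, depending on $g_0$, times the mass of $\mu_n(v)$. So $\mu_n(v,v')$ is bounded for each pair $v,v'$. After passing to a subsequence, all these measures converge weakly, to limits $\mu(v,v')$. The measure $\mu_0=\sum_i\mu(v_i)$ has mass one. Since $Z_n\to\infty$, each $\mu(v)$ is supported on the set of limits
\begin{equation}\label{eq:limits}
\zeta=\lim_k\theta(g_k),\qquad t(g_k)\to\infty,\quad\ell(g_kv)\neq0.
\end{equation}

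Consider any sequence with $t(g_k)\to\infty$ and $\theta(g_k)\to\zeta$. For $y\in\cB$, put $y_k=\pr_{g_k^{-1}Y}(y)$. Projections onto convex sets do not increase distances, so $d(y_k,\theta(g_k))\leq d(o,y)$ and $y_k\to\zeta$. Moreover,
\[
b_{y_k}(y)\leq d(y,g_k^{-1}Y)-t(g_k)\leq b_{\theta(g_k)}(y).
\]
It follows that
\begin{equation}\label{eq:busemann}
d(y,g_k^{-1}Y)-t(g_k)\longrightarrow b_\zeta(y).
\end{equation}
The convergence is locally uniform in $y$, since these functions are $1$-Lipschitz. Taking $y=g_0^{-1}o$, we obtain
\[
\theta(g_kg_0^{-1})\to g_0\zeta,\qquad t(g_kg_0^{-1})-t(g_k)\to b_\zeta(g_0^{-1}o).
\]
Substitute $g\mapsto gg_0^{-1}$ in the integral defining $\mu_n(g_0v)$. By \eqref{eq:slow} and the compactness of $\overline\cB$, the limit is
\begin{equation}\label{eq:conformal}
\mu(g_0v)(f)=\int_{\partial\cB}f(g_0\zeta)\,e^{-2s\,b_\zeta(g_0^{-1}o)}\,d\mu(v)(\zeta).
\end{equation}

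Suppose that $s=0$. Then $\mu(v,v')(1)$ is a nonzero invariant form, so it is a positive multiple of the inner product of $V$. The function
\[
\phi_{n,v}(g)=Z_n^{-1/2}\,w_n(t(g))^{1/2}\,\ell(gv)
\]
belongs to $\uInd_H^G\sigma$. By \eqref{eq:slow}, its diagonal matrix coefficient at $g_0$ tends to $\mu(g_0v,v)(1)$. The convergence is uniform on compact sets, because all the $\phi_{n,v}$ are fixed by one open subgroup. This proves (1).

We turn to (2). Let $v\in V_{x,\xi}$, and let $\zeta$ and $g_k$ be as in \eqref{eq:limits}. Apply Proposition~\ref{prp:inward}(2) to the translate of $(x,\xi)$ by $g_k$. For large $k$, we obtain $z_k\in D(x,\xi)$ with $d(x,z_k)=\epsilon_x$ and
\[
d(z_k,g_k^{-1}Y)\leq d(x,g_k^{-1}Y)-c_0\epsilon_x.
\]
Passing to a convergent subsequence and using \eqref{eq:busemann}, we find that
\begin{equation}\label{eq:closed}
\mu(v)\text{ is supported on the closed set }\{\zeta:c_\zeta(x,\xi)\geq c_0\}\qquad(v\in V_{x,\xi}).
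\end{equation}

Fix $\zeta$ in the support of $\mu_0$. If $A_G\subset H$, then $Y$ is stable under $A_G$, and \eqref{eq:busemann} shows that $b_\zeta$ is $A_G$-invariant. Choose continuous $G$-invariant functions $f_k\geq0$ on $\partial\cB$, with $\mu_0(f_k)=1$, whose supports shrink to $G\zeta$. The measures $f_k\mu(v,v')$ still satisfy \eqref{eq:conformal} and \eqref{eq:closed}. By \eqref{eq:conformal}, they are bounded for each pair $v,v'$. Replacing $\mu$ by a weak limit of these measures, we may assume that $\mu$ is nonzero and supported on $G\zeta\simeq G/P$.

By \eqref{eq:conformal}, each $\mu(v,v')$ is invariant under an open subgroup of $G$. It is therefore a smooth measure on $G/P$. Trivialize the line of densities at $\zeta$, and let $Q(v,v')$ be the value of $\mu(v,v')$ at $\zeta$. This is a form. It is nonzero, by \eqref{eq:conformal} and transitivity. Pushing forward by $p\in P$ multiplies densities at $\zeta$ by $\delta_P(p)$, and $b_\zeta(p^{-1}o)=-b_\zeta(po)$. Thus \eqref{eq:conformal} gives \eqref{eq:eigen}, and \eqref{eq:closed} gives \eqref{eq:support}.
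\end{proof}

\section{Steepest descent and the exponent of a limit form}\label{sec:descent}

The following proposition replaces Casselman's criterion. It does not involve $H$.

\begin{prp}\label{prp:descent}
Let $\zeta\in\partial\cB$, $s\in\mathbb R$ and $c_0>0$, and suppose that $V_o\neq0$. Let $Q$ be a nonzero form on $V$ satisfying \eqref{eq:eigen} and \eqref{eq:support}.
\begin{enumerate}[label=\textup{(\arabic*)},leftmargin=2em]
\item If $\nu\geq0$ and every smooth matrix coefficient of $\pi$ is $O\bigl(\Xi(g)e^{\nu d(o,go)}\bigr)$, then $s\leq\nu/c_0$.
\item If $\pi$ is square-integrable modulo the center and $b_\zeta$ is $A_G$-invariant, then $s<0$.
\end{enumerate}
\end{prp}

\begin{proof}
Write $b=b_\zeta$ and $P=P_\zeta$. By \eqref{eq:eigen}, $Q$ is invariant under every compact subgroup of $P$.

\smallskip
\emph{Step 1: the slowest marked point.}
The spaces $V_{x,\xi}$ span $V$, so $Q$ is nonzero on one of them. By Lemma~\ref{lem:finite}, among the marked points with this property there is one, $(y,\xi)$, of least speed $c$. By \eqref{eq:support}, $c\geq c_0$. Fix $v\in V_{y,\xi}$ with $Q(v)>0$, and consider the convex function
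\[
f=b+c\,d(y,\cdot).
\]
A \emph{state} consists of a marked point $(x,\eta)$ and a point $z\in D(x,\eta)\setminus\{x\}$ such that:
\begin{enumerate}[label=\textup{(S\arabic*)},leftmargin=3em]
\item $x\in[y,z]$, and $f$ is constant on $[y,z]$;
\item $f\geq f(y)$ on $D(x,\eta)$;
\item the vector $w=e_zv$ lies in $V_{x,\eta}$.
\end{enumerate}
The marked point $(y,\xi)$, with a point $z$ attaining the maximum in \eqref{eq:speed}, is a state with vector $v$. We fix it as the initial state.

\smallskip
\emph{Step 2: crossing a wall.}
Fix $T>0$, and consider a state with $d(y,x)<T$. Let $\tau$ be the cell of $z$, and let $J_\tau$ and $K_\tau$ be the corresponding groups. Follow the ray from $x$ through $z$ to the first point $x'\neq x$ that lies outside $\tau$ or at distance $T$ from $y$. Since $b$ is affine on the closure of $\tau$, the function $f$ is constant on $[y,x']$. By \eqref{eq:nested},
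\[
w\in V_{x'},\qquad \|w\|\leq\|e_{x'}v\|.
\]
If $d(y,x')=T$, we stop, and call $x'$ an \emph{endpoint} with vector $w$.

Otherwise decompose $w=\sum w_{\eta'}$ with $w_{\eta'}\in V_{x',\eta'}$. Here $\eta'$ runs over the characters of $J_{x'}/K_{x'}$ that agree with $\eta$ on $J_\tau$. Put
\[
\kappa(x')=\bigl[J_{x'}:J_\tau\,(P\cap J_{x'})\bigr].
\]
Components whose characters differ on $P\cap J_{x'}$ are orthogonal for $Q$. At most $\kappa(x')$ of the characters $\eta'$ have a given restriction to $P\cap J_{x'}$. The Cauchy--Schwarz inequality therefore gives
\begin{equation}\label{eq:step}
Q(w)\leq\kappa(x')\sum_{\eta'}Q(w_{\eta'}).
\end{equation}

We claim that $f\geq f(y)$ on $D(x',\eta')$ for each of these characters. Define convex sets $D_a$ for $a\in[x,x']$ by
\[
D_x=D(x,\eta),\qquad D_{x'}=D(x',\eta'),\qquad D_a=D(a,\eta|_{J_\tau})\quad\text{for }a\neq x,x'.
\]
Let $a'$ be an interior point of $[x,x']$ lying in the interior of $B_a$. Near $a'$, both $D_a$ and $D_{a'}$ consist of the points $z'$ such that $\eta$ is trivial on $K_{z'}\subset J_\tau$. Now $f(a)=f(a')$, and a local minimum of a convex function on a convex set is a global minimum. Hence $a$ minimizes $f$ on $D_a$ if and only if $a'$ minimizes $f$ on $D_{a'}$. This property is thus locally constant on $[x,x']$. It holds at $x$ by (S2), so it holds at $x'$. This proves the claim.

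For $z'\in D(x',\eta')$, the claim gives
\begin{equation}\label{eq:triangle}
b(x')-b(z')\leq c\,\bigl(d(y,z')-d(y,x')\bigr)\leq c\,d(x',z').
\end{equation}
So $(x',\eta')$ has speed at most $c$. Suppose that $Q(w_{\eta'})\neq0$. By the minimality of $c$, the speed is then equal to $c$. Choose $z'$ attaining it. Both inequalities in \eqref{eq:triangle} are now equalities, so $x'\in[y,z']$ and $f$ is constant on $[y,z']$.

In an apartment containing $[y,z']$, the cell $\tau$ and the point $z'$ lie in opposite directions from $x'$. Hence \eqref{eq:local} gives $J_{x'}=J_\tau K_{z'}$. It follows that $\eta'$ is the only character in the sum that is trivial on $K_{z'}$. By Lemma~\ref{lem:geodesic},
\[
w_{\eta'}=e_{z'}w=e_{z'}v.
\]
Thus $(x',\eta')$ and $z'$ form a new state, with vector $w_{\eta'}$. Different characters $\eta'$ lead to different directions at $x'$.

\smallskip
\emph{Step 3: iteration.}
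Apply Step 2 repeatedly, discarding the components on which $Q$ vanishes. Each branch traces a geodesic issuing from $y$ that changes cell at each step. The ball of radius $T$ meets only finitely many cells, and cells are convex, so the process terminates. Geodesics in $\cB$ are unique, so distinct branches have distinct endpoints. Let $\Sigma$ be the set of endpoints. From \eqref{eq:step} we obtain
\begin{equation}\label{eq:iterated}
Q(v)\leq\sum_{z\in\Sigma}\kappa_z\,\|Q\|_z\,\|e_zv\|^2.
\end{equation}
Here $\kappa_z$ is the product of the numbers $\kappa(x')$ along $[y,z]$, and $\|Q\|_z$ is the maximum of $Q$ on the unit sphere of $V_z$.

\smallskip
\emph{Step 4: the estimates.}
Fix an adapted apartment $\cA$ containing $y$, with torus $S$. For $z\in\Sigma$, the function $b$ is affine on $[y,z]$, with slope $-c$. By Lemma~\ref{lem:affine},
\[
z=k(y+Tu),\qquad k\in P\cap G_y,
\]
where $u$ is a unit vector with $\langle\zeta,u\rangle=c$. All the segments $[y,z]$ have the same germ at $y$, and this germ has a finite $G_y$-orbit. So $u$ belongs to a finite set $\cU$ that is independent of $T$. For $u\in\cU$, let $a_+$, $a_0$ and $a_-$ be the sums of $\lambda_\alpha(u)$ over the roots with $\alpha(u)>0$ for which $\alpha(\zeta)$ is positive, zero and negative, respectively. All constants below are independent of $T$.

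First we bound $\kappa_z$. After translating by $k^{-1}$, we may work in $\cA$. By \eqref{eq:local}, the group $J_\tau(P\cap J_{x'})$ contains $K_{x'}$, $Z_r$ and every $U_{\alpha,x',r}$ except possibly those with $\alpha(u)>0>\alpha(\zeta)$. Therefore
\[
\kappa(x')\leq\prod_{\alpha(u)>0>\alpha(\zeta)}[U_{\alpha,x',r}:U_{\alpha,x',r+}].
\]
For each such $\alpha$, by (M2), the product of these indices along the segment is at most $[U_{\alpha,y+Tu,r}:U_{\alpha,y,r}]$. So \eqref{eq:volume} gives
\begin{equation}\label{eq:est1}
\kappa_z\leq Ce^{Ta_-}.
\end{equation}

Next we count the endpoints with a given $u$. The group $P\cap K_y$ has finite index in $P\cap G_y$, and $K_{y+Tu}$ fixes $y+Tu$. By (M1), (M2) and \eqref{eq:volume}, the number of these endpoints is at most
\begin{equation}\label{eq:est2}
C\prod_{\alpha(\zeta)\geq0,\ \alpha(u)<0}[U_{\alpha,y,r+}:U_{\alpha,y+Tu,r+}]\leq Ce^{T(a_0+a_-)}.
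\end{equation}

Now write $y+Tu=ay_1$, where $a\in S$ translates $\cA$ by $Tu+O(1)$ and $y_1$ lies in a fixed bounded set. Only finitely many spaces $V_{y_1}$ occur, and $V_z=kaV_{y_1}$. We have $b(ao)=-cT+O(1)$ and
\[
\log\delta_P(a)=T\sum_{\alpha(\zeta)>0}\lambda_\alpha(u)+O(1)=T(a_+-a_-)+O(1).
\]
So \eqref{eq:eigen} gives
\begin{equation}\label{eq:est3}
\|Q\|_z\leq Ce^{T(a_+-a_-)}e^{-2scT}.
\end{equation}

Finally, $\|e_zv\|^2$ is the sum of the numbers $|\langle av',k^{-1}v\rangle|^2$, where $v'$ runs over an orthonormal basis of $V_{y_1}$. The vectors $k^{-1}v$ form a finite set. By \eqref{eq:Xi},
\begin{equation}\label{eq:est4}
\|e_zv\|^2\leq C(1+T)^Ne^{-T(a_++a_0+a_-)}E(T)^2.
\end{equation}
In case (1) we may take $E(T)=e^{\nu T}$. In case (2), $b$ descends to a $1$-Lipschitz function on the reduced building, so $\bar d(y,z)\geq cT$. We may then take $E(T)=(1+T)^{-M}$ for any $M$.

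Insert \eqref{eq:est1}--\eqref{eq:est4} in \eqref{eq:iterated}. For each $u\in\cU$ the root contributions cancel:
\[
a_-+(a_0+a_-)+(a_+-a_-)-(a_++a_0+a_-)=0.
\]
Hence, for every $T>0$,
\[
0<Q(v)\leq C(1+T)^Ne^{-2scT}E(T)^2.
\]
Let $T\to\infty$. In case (1) we obtain $s\leq\nu/c\leq\nu/c_0$. In case (2), taking $2M>N$, we obtain $s<0$.
\end{proof}

\section{Smooth distinction and the Plancherel support}\label{sec:proofs}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:growth}]
There is nothing to prove if $s(\ell)=-\infty$. Otherwise $\ell\neq0$, and $s(\ell)$ is finite by Proposition~\ref{prp:inward}(1). Increase the level $r$ until $V_o\neq0$. Proposition~\ref{prp:limit}(2) gives a form with exponent $s=s(\ell)$, and Proposition~\ref{prp:descent} gives both assertions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tempered}]
By Lemma~\ref{lem:dense}, there is a nonzero $\ell\in\Hom_H(\pi,\sigma)$ of finite level. By Theorem~\ref{thm:growth}(1), $s(\ell)\leq0$. If $s(\ell)=0$, apply Proposition~\ref{prp:limit}(1). If $s(\ell)<0$, then
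\begin{equation}\label{eq:embedding}
v\longmapsto\bigl(g\mapsto\ell(gv)\bigr)
\end{equation}
is a nonzero $G$-map from $V$ to $\uInd_H^G\sigma$. By Schur's lemma it is a multiple of an isometry, so $\pi$ is a subrepresentation of $\uInd_H^G\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:discrete}]
Smooth vectors of $\uInd_H^G\sigma$ are locally constant functions. Thus evaluation at the identity is defined, and it is injective on $G$-maps. Its image consists of those $\ell$ for which \eqref{eq:embedding} takes values in $\uInd_H^G\sigma$. By Theorem~\ref{thm:growth}(2), this image contains every map of finite level. By Lemma~\ref{lem:dense}, the image and $\Hom_H(\pi,\sigma)$ have the same restriction to each finite-dimensional subspace of $V$. This gives the density. It also shows that $\dim\Hom_H(\pi,\sigma)$ is at most the dimension of the image when the latter is finite, which proves the remaining assertions.
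\end{proof}

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:centralizer}]
Let $a$ centralize $H$, and let $\ell\neq0$ satisfy $\ell(av)=\chi\,\ell(v)$ for a scalar $\chi$. By Lemma~\ref{lem:dense}, $\ell$ has finite level. Left multiplication by $a$ preserves the measure on $X$. Choose $v$ and a compact open set $\Omega\subset X$ on which $\|\ell(gv)\|$ is not identically zero. Then
\begin{equation}\label{eq:translate}
\int_{a^n\Omega}\|\ell(gv)\|^2\,dg=|\chi|^{2n}\int_\Omega\|\ell(gv)\|^2\,dg,\qquad n\in\mathbb Z,
\end{equation}
and $t\leq C(1+|n|)$ on $a^n\Omega$. If $|\chi|\neq1$, the integral in \eqref{eq:critical} diverges for small $s>0$. This contradicts Theorem~\ref{thm:growth}(1), and proves (1).

For (2), let $S'$ be the given torus. The algebraic group $HS'$ has a rational character that is trivial on $H$ and nontrivial on $S'$. Choose $a\in S'$ at which this character has absolute value different from one. Since $HS'$ is closed in $G$, the sets $a^n\Omega$ leave every compact subset of $X$. If $\Hom_H(\pi,\sigma)\neq0$, take an eigenvector $\ell$ for $a$. By (1), the integrals \eqref{eq:translate} are all equal and positive. Hence $g\mapsto\ell(gv)$ is not square-integrable, contrary to Theorem~\ref{thm:growth}(2).
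\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:symplectic}]
The representations $\pi_n\times\pi_{n+1}$ are distinguished by \cite[Theorem~1.3]{Muk}. Let $\mathcal T$ be the set of these representations. By \cite[Theorem~1.2]{Muk}, $L^2(\Sp_{2n}\backslash\GL_{2n+1})$ is a direct integral of members of $\mathcal T$. So Theorem~\ref{thm:tempered} shows that every distinguished irreducible tempered representation lies in the closure of $\mathcal T$.

An irreducible tempered representation of $\GL_{2n+1}$ is a product of square-integrable representations, and the multiset of their degrees is locally constant on the tempered dual \cite{Plymen}. The representation belongs to $\mathcal T$ exactly when some of these degrees add up to $n$. Hence $\mathcal T$ is closed in the tempered dual.
\end{proof}

\begin{rmk}
Neither hypothesis of Theorem~\ref{thm:tempered} can be omitted. The complementary series of $\PGL_2$ show that temperedness of $\pi$ is needed, and \cite[Theorem~1.5]{Muk} shows that reductivity of $H$ is needed. We have not treated models twisted by a character of a unipotent radical. We also make no claim about exact multiplicities at tempered representations that are not square-integrable.
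\end{rmk}

\begin{thebibliography}{CHH88}

\bibitem[AB08]{AB} P.~Abramenko and K.~S. Brown, \emph{Buildings: Theory and Applications}, Grad. Texts in Math. 248, Springer, 2008.

\bibitem[Ber88]{Bernstein} J.~Bernstein, \emph{On the support of Plancherel measure}, J. Geom. Phys. \textbf{5} (1988), 663--710.

\bibitem[BS17]{BS} M.~Bestvina and G.~Savin, \emph{Bounded contractions for affine buildings}, arXiv:1708.03707.

\bibitem[BH99]{BH} M.~Bridson and A.~Haefliger, \emph{Metric Spaces of Non-Positive Curvature}, Grundlehren Math. Wiss. 319, Springer, 1999.

\bibitem[BT72]{BT} F.~Bruhat and J.~Tits, \emph{Groupes r\'eductifs sur un corps local, I}, Publ. Math. IH\'ES \textbf{41} (1972), 5--251.

\bibitem[CHH88]{CHH} M.~Cowling, U.~Haagerup and R.~Howe, \emph{Almost $L^2$ matrix coefficients}, J. Reine Angew. Math. \textbf{387} (1988), 97--110.

\bibitem[KP23]{KP} T.~Kaletha and G.~Prasad, \emph{Bruhat--Tits Theory: A New Approach}, Cambridge Univ. Press, 2023.

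\bibitem[KT10]{KT} S.~Kato and K.~Takano, \emph{Square integrability of representations on $p$-adic symmetric spaces}, J. Funct. Anal. \textbf{258} (2010), 1427--1451.

\bibitem[Kem78]{Kempf} G.~Kempf, \emph{Instability in invariant theory}, Ann. of Math. \textbf{108} (1978), 299--316.

\bibitem[Lan00]{Landvogt} E.~Landvogt, \emph{Some functorial properties of the Bruhat--Tits building}, J. Reine Angew. Math. \textbf{518} (2000), 213--241.

\bibitem[MS10]{MS} R.~Meyer and M.~Solleveld, \emph{Resolutions for representations of reductive $p$-adic groups via their buildings}, J. Reine Angew. Math. \textbf{647} (2010), 115--150.

\bibitem[MP94]{MP} A.~Moy and G.~Prasad, \emph{Unrefined minimal $K$-types for $p$-adic groups}, Invent. Math. \textbf{116} (1994), 393--408.

\bibitem[Muk26]{Muk} S.~Mukherjee, \emph{Plancherel decompositions and distinctions for $\Sp_{2n}\backslash\GL_{2n+1}$ and $P(\Sp_{2n})\backslash\GL_{2n}$}, arXiv:2610.23737.

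\bibitem[Pat76]{Patterson} S.~J. Patterson, \emph{The limit set of a Fuchsian group}, Acta Math. \textbf{136} (1976), 241--273.

\bibitem[Ply90]{Plymen} R.~Plymen, \emph{Reduced $C^*$-algebra for reductive $p$-adic groups}, J. Funct. Anal. \textbf{88} (1990), 251--266.

\bibitem[SV17]{SV} Y.~Sakellaridis and A.~Venkatesh, \emph{Periods and harmonic analysis on spherical varieties}, Ast\'erisque \textbf{396} (2017).

\bibitem[SS97]{SS} P.~Schneider and U.~Stuhler, \emph{Representation theory and sheaves on the Bruhat--Tits building}, Publ. Math. IH\'ES \textbf{85} (1997), 97--191.

\bibitem[Sul79]{Sullivan} D.~Sullivan, \emph{The density at infinity of a discrete group of hyperbolic motions}, Publ. Math. IH\'ES \textbf{50} (1979), 171--202.

\bibitem[Tak]{Takeda} S.~Takeda, \emph{On relatively tempered representations for $p$-adic symmetric spaces}, preprint.

\bibitem[Wal03]{Wal} J.-L. Waldspurger, \emph{La formule de Plancherel pour les groupes $p$-adiques (d'apr\`es Harish-Chandra)}, J. Inst. Math. Jussieu \textbf{2} (2003), 235--333.

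\bibitem[Zha16]{Zhang} C.~Zhang, \emph{Local periods for discrete series representations}, J. Funct. Anal. \textbf{271} (2016); arXiv:1509.06166.

\end{thebibliography}

\end{document}
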